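\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\geom}{\mathrm{geom}}
\newcommand{\spec}{\mathrm{spec}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}

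\title{Counting Cusp Forms of Given Conductor over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Drinfeld, for $n=2$, and Yu, for all $n$, computed the number of everywhere unramified cuspidal representations of $\GL_n$ over a function field, and exact counts are known for several kinds of tame ramification. We give an exact formula for the number of cuspidal representations with an arbitrary conductor, in every rank and on every curve. In particular, their generating series by the degree of the conductor is a rational function.
\end{abstract}

\maketitle

\section{Introduction}

The dimension problem asks for the exact number of cusp forms of a given level. Over a function field there are no archimedean parameters to fix, and the problem makes sense for $\GL_n$ in every rank: up to twist, only finitely many cuspidal representations have a given conductor. By the Langlands correspondence \cite{Laf02}, it amounts to counting the irreducible $\ell$-adic sheaves on a curve with a given Artin conductor.

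The first answers were for $\GL_2$. Harder, Li and Weisinger \cite{HLW80} found dimension formulas with level, and Drinfeld \cite{Dri81} expressed the unramified count through the Frobenius eigenvalues of the curve. Deligne \cite{Del15} asked what happens in higher rank and with ramification. In this paper we solve the dimension problem for every rank and every conductor.

We first fix notation. Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\FF_q$, with function field $F$ and ad\`ele ring $\AAA$. Define $\deg$ on $\GL_n(\AAA)$ by $|\det|=q^{\deg}$. For a representation $\pi$ and $\lambda\in\CC^\times$ put $\pi_\lambda=\pi\otimes\lambda^{\deg}$; these will be called the \emph{twists} of $\pi$. The number $r(\pi)$ of $\lambda$ with $\pi_\lambda\cong\pi$ divides $n$. For an effective divisor $D$, set
$$a_n(D)=\sum_{\pi}\frac1{r(\pi)},$$
where $\pi$ runs over the twist classes of cuspidal representations of $\GL_n(\AAA)$ of conductor $D$. Thus $n\,a_n(D)$ is the number of cuspidal representations of conductor $D$ whose central character is trivial on a fixed id\`ele of degree one.

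The exact counts closest to ours are the following.
\begin{itemize}
\item Deligne and Flicker \cite{DF13} treated, in every rank, representations that are Steinberg at two or more places and unramified elsewhere.
\item For $n=2$, Flicker \cite{Fli15} allowed a single Steinberg place, and Yu \cite{Yu23a} allowed arbitrary tame ramification in odd characteristic.
\item In \cite{Yu23}, Yu computed $a_n(0)$ for all $n$. His formula is a recursion in $n$, whose input is Schiffmann's count of indecomposable vector bundles \cite{Sch16,Mel20a}.
\item In \cite{Yu23b}, Yu treated tame, regular semisimple ramification in general position, in every rank.
\end{itemize}
For $n\ge3$, each of these results either has no ramification or imposes tame local conditions that exclude Eisenstein series. Fixing the conductor does not exclude them, and it allows wild ramification. To our knowledge, no formula for $a_n(D)$ was known for general $n$ even when $D$ is a single point.

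To state our formula, take a variable $t_x$ for each place $x$ and write $t^D=\prod t_x^{D_x}$. For a scalar $\alpha$, let $\alpha t$ denote the family $(\alpha^{\deg x}t_x)_x$. Put
$$\zeta(t)=\prod_x(1-t_x)^{-1},\qquad a_n(t)=\sum_Da_n(D)t^D.$$
For a partition $\mu$, let $n_1\ge n_2\ge\cdots$ be the conjugate partition, and write $(i,j)\in\mu$ when $1\le j\le\mu_i$. Let $\Omega_\mu(y)$ be Schiffmann's rational function. It depends only on $q$ and the zeta function of $X$, and is written out in Theorem \ref{Schiffmann}. Define
\begin{align*}
\Omega_X(z,y,t)&=\sum_\mu z^{|\mu|}\,\Omega_\mu(y)\prod_{(i,j)\in\mu}\frac{\zeta(q^iy^{j-1}t)}{\zeta(q^{i-1}y^{j-1}t)},\\
Z^{\geom}&=\Omega_X(z,y,t)\prod_{\pp\ne1}\Omega_{X\otimes k(\pp)}(z^{\deg\pp},y^{\deg\pp},0),
\end{align*}
where $\pp$ runs over the closed points of $\mathbb G_m$ over $\FF_q$. On the other side, let $\Li_2(w)=\sum_{k\ge1}w^k/k^2$ and define $P_n(t)$ and $Z^{\spec}$ by
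\begin{align*}
\sum_{n\ge0}P_n(t)z^n&=\exp\Big(\frac1{1-y}\sum_{n\ge1}\sum_Da_n(D)\Li_2(z^nt^D)\Big),\\
Z^{\spec}&=\sum_\mu z^{|\mu|}y^{(1-g)\sum n_j^2}\,P_{n_1-n_2}(y^{-n_1}t)\prod_{j\ge2}P_{n_j-n_{j+1}}(0)\prod_{i=0}^{n_1-1}\zeta(y^{-i}t).
\end{align*}
Let $Z^{\spec}_{<n}$ be the same series with $a_m$ replaced by $0$ for all $m\ge n$.

\begin{thm}\label{Thm1}
For every $n$ and $D$, the coefficient of $z^nt^D$ in $\log(Z^{\geom}/Z^{\spec})$ is a rational function of $y$ with no pole at $y=1$. Consequently
$$a_n(t)=\zeta(t)^{-n}\,\lim_{y\to1}\,(1-y)\,[z^n]\log\big(Z^{\geom}/Z^{\spec}_{<n}\big).$$
\end{thm}

Like Yu's formula, this is a finite recursion in $n$. By Reeder's formula for old vectors \cite{Ree91}, $n$ times the limit is the generating series for the dimensions of the spaces of cusp forms of level $K_1(D)$ that are invariant under the chosen id\`ele. The factor $\zeta(t)^{-n}$ is the generating-series form of the alternating sum with which Binder \cite{Bin16} removes old forms. The theorem has the following consequences.

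\begin{thm}\label{Thm2}
\begin{enumerate}[(1)]
\item Fix $g$, $n$, and the degrees and multiplicities of the points of $D$. Then $a_n(D)$ is given, for all $X$ and $q$, by one Laurent polynomial in the Frobenius eigenvalues of $X$ with coefficients in $\QQ(q)$. In particular it does not depend on the position of the points of $D$.
\item The series $\sum_Da_n(D)T^{\deg D}$ is a rational function of $T$.
\end{enumerate}
\end{thm}

For $D=0$ and $n\le3$, Theorem \ref{Thm1} reproduces the examples in \cite{Yu23}. For $n=2$ and $X=\mathbb P^1$ over $\FF_2$, the series in (2) begins with $\frac{423}2T^4$. The four earlier coefficients cancel, as they must, since $L(s,\pi)$ is a polynomial of degree $\deg D-4$.

The proof counts vector bundles with a level structure in two ways. The main difficulty is the continuous spectrum, because intertwining operators act on old vectors by matrices that do not commute. We show that level-raising operators give a Wiener--Hopf factorization of all these matrices at once. An index argument then turns the spectral side into a count of lattice points, in which a representation enters only through a few integers. Note that we fix the conductor and not the local monodromy, so we make no claim about Deligne's conjectures for fixed local monodromy.

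Section \ref{sec:2} collects prerequisites. Section \ref{sec:3} contains the local theory. Sections \ref{sec:4} and \ref{sec:5} carry out the geometric and the spectral count, and in section \ref{sec:6} we compare them to prove Theorems \ref{Thm1} and \ref{Thm2}.

\section{Pairs, generating series, and other prerequisites}\label{sec:2}

Fix a uniformizer $\varpi_x$ at each place, and let $\varpi_D$ be the id\`ele $(\varpi_x^{D_x})$. As usual, $K_1(D)$ consists of the integral invertible matrices whose last row is congruent to $(0,\dots,0,1)$ modulo $D$.

\begin{defn}\label{pairs}
A \emph{pair} $(E,v)$ is a vector bundle $E$ on $X$ with a section $v$ of $E\otimes(F/\mathcal O_X)$. Its \emph{level} $\lev v$ is the smallest effective divisor $D$ with $\varpi_Dv=0$. Let $E'\subset E$ be a subbundle with quotient $E''$. Let $v''$ be the image of $v$, let $D''$ be its level, and put $v'=\varpi_{D''}v$. Then $(E',v')$ is a pair of level $D-D''$.
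\end{defn}

Pairs are always counted up to isomorphism. Those of rank $n$ and level $D$ form the set $\GL_n(F)\backslash\GL_n(\AAA)/K$, where $K$ is conjugate to $K_1(D)$.

Let $\kappa_1\ge\dots\ge\kappa_n$ be the Harder--Narasimhan slopes of $E$, with multiplicity. We write $E\le0$ if $\kappa_1\le0$, and we put $\gap_{n'}=\kappa_{n'}-\kappa_{n'+1}$. A \emph{split pair} of type $n'$ is a couple $((E',v'),(E'',v''))$ of ranks $n'$ and $n-n'$. Its level is the sum of the two levels, and its $\gap_{n'}$ is the least slope of $E'$ minus the greatest slope of $E''$. Constant terms along the parabolic of type $(n',n-n')$ are functions on split pairs.

\begin{lem}\label{cusp}
Given $n$ and $D$, there is a constant $C$ such that Definition \ref{pairs}, applied to the Harder--Narasimhan subbundle of rank $n'$, is a bijection between pairs and split pairs of level $D$ in the region $\gap_{n'}>C$.
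\end{lem}
\begin{proof}
For large $C$ we have $\Ext^1(E'',E'(-D))=0$. So $E$ splits, and $\Hom(E'',E')$ maps onto the homomorphisms over $D$. The resulting automorphisms of $E$ act transitively on the $v$ with given $v'$ and $v''$.
\end{proof}

In this region a function therefore equals its constant term. We normalize constant terms by the square root of the modulus character, and choose measures so that this identification is an isometry.

Next we recall the functions $\Omega_\mu$. By definition,
$$\Omega_\mu(y)=\sum_{(E,\xi)}\frac{y^{-\deg E}}{|\Aut(E,\xi)|},$$
where $E\le0$ and $\xi$ is a nilpotent endomorphism of $E$ with generic Jordan type $\mu$. Let $\alpha_k$ and $q/\alpha_k$, for $1\le k\le g$, be the Frobenius eigenvalues of $X$. Put $Q(w)=\prod_k(1-w/\alpha_k)$ and
$$N_\mu(w)=\prod(y^a-wq^{l+1})(y^{a+1}-w^{-1}q^l),$$
the product being over the boxes of $\mu$, with arm length $a$ and leg length $l$. The next result is due to Schiffmann, who works with the dual bundles. We give it in Mellit's form.

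\begin{thm}[{\cite[\S5]{Sch16}, \cite{MS14}, \cite[\S\S3--4]{Mel20a}}]\label{Schiffmann}
Let $\mu$ have $\ell$ parts. Then $\Omega_\mu=f_\mu\,N_\mu(1)^{-1}\prod_kN_\mu(\alpha_k^{-1})$, where $f_\mu$ is the value at $w_i=q^{i-\ell}y^{\mu_i}$ of
$$\prod_i\frac{Q(1)}{Q(w_i)}\sum_{\sigma\in S_\ell}\sigma\Big\{\prod_{i>j}\frac{Q(w_i/w_j)}{(1-w_i/w_j)\,Q(qw_i/w_j)}\prod_{i>j+1}\Big(1-\frac{qw_i}{w_j}\Big)\prod_{i\ge2}(1-w_i)\Big\}.$$
The product $N_\mu(1)\Omega_\mu$ is a Laurent polynomial in $q$, $y$ and the $\alpha_k$. If $g=0$ then $f_\mu=1$.
\end{thm}

We will use three standard facts about automorphic forms.
\begin{itemize}
\item The discrete spectrum consists of the representations $\Speh(\pi,k)$, with $\pi$ unitary cuspidal, each occurring once \cite{MW89}. The local components of $\pi$ are tempered \cite{Laf02}.
\item For discrete $\Pi_1,\dots,\Pi_\ell$, the Eisenstein series induced from $\Pi_{1,\lambda_1}\otimes\dots\otimes\Pi_{\ell,\lambda_\ell}$ are regular on the torus $|\lambda_j|=1$, and the intertwining operators are unitary there. Integration over the torus is a bounded map from square-integrable sections of the induced representations to $L^2(\GL_n(F)\backslash\GL_n(\AAA))$. Restrict it to sections equivariant under self-twists and under permutations of equal $\Pi_j$, and sum over multisets of twist classes. The result is an isomorphism \cite[Ch.~VI]{MW95}.
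\item Let $\pi,\pi'$ be unitary cuspidal of ranks $m,m'$. In the variable $u=q^{-s}$, the function $L(u,\pi\times\pi'^\vee)$ is rational. Its degree is $(2g-2)mm'$ plus the degree of the conductor, and its zeros lie in $q^{-1}<|u|<1$. It has no poles unless $\pi'$ is a twist of $\pi$. If $\pi'=\pi$, its poles are simple and lie at $u^{r(\pi)}=1$ and $(qu)^{r(\pi)}=1$ \cite{Laf02}.
\end{itemize}

Finally, we need two lemmas on generating series, both based on the Mayer cluster expansion. Suppose given a set of \emph{particles}, each with a positive rank and an integer degree, and hence a slope. Assume there are finitely many of each rank and degree. Fix $N$, and call a multiset of particles of total rank at most $N$ a \emph{configuration}. Let $w$ be a function on configurations with values in a commutative $\QQ$-algebra and $w(\emptyset)=1$. We call $w$ \emph{local} if, for some $C$,
\begin{itemize}
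\item $w(A)=0$ when $A$ has a particle of slope greater than $C$, and
\item $w(A\sqcup A')=w(A)w(A')$ when all slopes in $A$ exceed all slopes in $A'$ by more than $C$.
\end{itemize}
Let $Z(w)=\sum_Aw(A)\mathbf z^A$, with one variable for each particle, modulo terms of rank greater than $N$.

\begin{lem}\label{boundary}
If two local functions $w,w'$ agree on configurations whose slopes are all sufficiently negative, then $\log Z(w)-\log Z(w')$ has finitely many terms.
\end{lem}
\begin{proof}
The coefficient of $\mathbf z^A$ in $\log Z(w)$ depends only on the values of $w$ on submultisets of $A$. It vanishes if $A$ has a slope greater than $C$. It also vanishes if the slopes of $A$ have a gap greater than $C$, because $Z(w)$ then factors after the variables outside $A$ are set to zero. So the two coefficients can differ only if all slopes of $A$ lie in a fixed bounded interval.
\end{proof}

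Now put $y=e^{-\epsilon}$. Let $G$ be a power series in finitely many variables $\xx$, with constant term $1$, whose coefficients are Laurent series in $\epsilon$ over a commutative $\QQ$-algebra. We say that $G$ \emph{has residue} $W$ if $\log G=W/\epsilon+O(1)$. A \emph{multiplier} is a function of the exponent $\gamma$ of the form $\Phi(\gamma)=\exp\sum_{k\ge0}\epsilon^kp_k(\gamma)$, where $p_k$ is a polynomial of degree at most $k+1$ with $p_k(0)=0$, and $p_0$ has nilpotent coefficients. Let $G^\Phi$ be obtained from $G$ by multiplying the coefficient of $\xx^\gamma$ by $\Phi(\gamma)$. The next lemma is a variant of the invariance of admissible series under quadratic twists \cite{KS11}.

\begin{lem}\label{twist}
If $G$ has residue $W$, then $G^\Phi$ has a residue, which depends only on $W$ and $\Phi$. It is unchanged if $\Phi$ is multiplied by $y^{\ell(\gamma)}$ with $\ell$ linear.
\end{lem}
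\begin{proof}
Write $\log G=\sum G_\gamma\xx^\gamma$, so that
$$G^\Phi=\sum_k\frac1{k!}\sum_{\gamma_1,\dots,\gamma_k}\Phi(\gamma_1+\dots+\gamma_k)\prod_iG_{\gamma_i}\xx^{\gamma_i}.$$
By M\"obius inversion, $\Phi(\sum\gamma_i)=\prod_i\Phi(\gamma_i)\prod_{|J|\ge2}(1+f_J)$, where $\log(1+f_J)$ is the finite difference of $\log\Phi$ at $0$ with steps $\gamma_i$, $i\in J$. Hence $f_J=O(\epsilon^{|J|-1})$. Expand the product as a sum over hypergraphs on $\{1,\dots,k\}$. By the exponential formula, $\log G^\Phi$ is given by the same expression restricted to connected hypergraphs. Each of these is $O(\epsilon^{k-1})$, while $G_\gamma=W_\gamma/\epsilon+O(1)$. This proves the first claim. The change in the second claim only multiplies the variables by powers of $y$.
\end{proof}

\section{New vectors in induced representations}\label{sec:3}

In this section only, $F$ is a non-archimedean local field with integers $\oo$, uniformizer $\varpi$ and residue field of order $q$. We write $\nu=|\det|=q^{\deg}$, and $\times$ for normalized parabolic induction. A pair is now a lattice $L\subset F^n$ with a vector $v\in F^n/L$. Its level is the least $r$ with $\varpi^rv=0$. We put $\deg(\gamma\oo^n)=\deg\gamma$.

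For a smooth representation $\sigma$ of $\GL_n(F)$, let $V_r(\sigma)$ be the space of equivariant $\sigma$-valued functions on pairs of level $r$, and let $V(\sigma)=\bigoplus_rV_r(\sigma)$. Put $L_r=\oo^{n-1}\oplus\varpi^r\oo$. Evaluation at $(L_r,e_n)$ identifies $V_r(\sigma)$ with $\sigma^{K_1(r)}$, so $V$ is exact.

\begin{thm}[\cite{JPS81}, \cite{Ree91}]\label{Reeder}
If $\sigma$ is irreducible and generic of conductor $c$, then $\sum_r\dim V_r(\sigma)\,t^r=t^c(1-t)^{-n}$.
\end{thm}

Extend $f\in V_r(\sigma)$ by zero to pairs of other levels, and put
$$H(Z)f(L,v)=\sum_{L\subset L^+\subset\varpi^{-1}L}q^{-i(n-i)/2}Z^if(L^+,v),\qquad i=\dim L^+/L.$$
This function is supported in levels $r+1$ and $r$. Call its two parts $\theta(Z)f$ and $\eta(Z)f$, respectively. For $v$ of level $r$, also put
$$\eta'(Z)f(L,v)=q^{-n}\sum_{\varpi w=v}H(Z)f(L,w).$$
Write $\theta(Z)=\sum_{i=1}^n\theta_iZ^i$, and similarly for $\eta$ and $\eta'$. The $\theta_i$ are Reeder's level-raising operators. They commute, because spherical Hecke operators do. Note that $\eta_0=1$ and that $\eta'_n$ is the action of the central element $\varpi^{-1}$.

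\begin{lem}\label{coproduct}
There is a graded identification $V(\sigma_1\times\sigma_2)=V(\sigma_1)\otimes V(\sigma_2)$, under which
$$\theta(Z)=\theta(Z)\otimes\eta(Z)+\eta'(Z)\otimes\theta(Z).$$
\end{lem}
\begin{proof}
Let the ranks be $n_1,n_2$. As in Definition \ref{pairs}, the subspace $F^{n_1}$ attaches to $(L,v)$ pairs $(L',v')$ and $(L'',v'')$ whose levels add up to that of $v$. The fibres of this map are the orbits of the unipotent radical. This gives the identification: $f_1\otimes f_2$, evaluated at the identity of the group, is
$$q^{(n_2\deg L'-n_1\deg L'')/2}f_1(L',v')\otimes f_2(L'',v'').$$

Prescribe the lattices $(L^+)'$ and $(L^+)''$, of dimensions $i_1$ and $i_2$ over $L'$ and $L''$. There are $q^{(n_1-i_1)i_2}$ choices for $L^+$. This number, the power of $q$ just displayed, and $q^{-i(n-i)/2}$ combine to give $q^{-i_1(n_1-i_1)/2-i_2(n_2-i_2)/2}$.

Suppose the level of $v$ drops on passing to $L^+$. If the level of $v''$ is unchanged, then $v'$ is replaced by its image, whose level must drop. This gives the first term. If the level of $v''$ drops, then $v'$ is replaced by the image of a solution of $\varpi w=v'$, and the solutions occur equally often as $L^+$ varies. This image must have the level of $v'$, which gives the second term.
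\end{proof}

The \emph{exponent} of an essentially unitary irreducible $\sigma$ is the real $e$ for which $\sigma\nu^{-e}$ is unitary. A \emph{standard module} is a product of essentially square-integrable representations with non-increasing exponents. The conductor of a product is the sum of the conductors of its factors. Whittaker functions are taken for an unramified additive character $\psi$.

\begin{lem}\label{standard}
For a standard module $\sigma$, the space $V(\sigma)$ is free of rank one over $\CC[\theta_1,\dots,\theta_n]$. The Whittaker function of a generator is nonzero at the identity.
\end{lem}
\begin{proof}
This is the argument of \cite{JPS81,Ree91}; see also \cite{Mat13}. For $f\in V_r(\sigma)$, let $W_f$ be the Whittaker function of $f(L_r,e_n)$. Attach to $f$ the formal series
$$\sum_\mu W_f(\diag(\varpi^\mu,1))\,\delta^{-1/2}(\varpi^\mu)\,s_\mu(Y_1,\dots,Y_{n-1}),$$
where $s_\mu$ is a Schur polynomial and $\delta$ is the modulus character of the Borel subgroup of $\GL_{n-1}$. By \cite{JS83}, a vector in a standard module is determined by the restriction of its Whittaker function to the mirabolic subgroup. So the series determines $f\in V_r(\sigma)$.

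On $f(L_r,e_n)$, the operator $\theta_i$ is a multiple of the Hecke operator of $\GL_{n-1}$ attached to $\diag(\varpi^{-1}1_{i-1},1_{n-i})$. By Pieri's rule it multiplies the series by a nonzero multiple of the elementary symmetric polynomial of degree $i-1$. Hence the monomials in the $\theta_i$, applied to a vector of lowest level, are independent. By Theorem \ref{Reeder} and Lemma \ref{coproduct}, they form a basis.

If $W_f(1)$ vanished for the generator, it would therefore vanish for all $f$. This is impossible, because the Kirillov model contains all functions of compact support modulo the unipotent subgroup.
\end{proof}

The residual spectrum forces us to allow characters as factors. A \emph{block} is an essentially square-integrable representation or an unramified character of some $\GL_k(F)$. Write $\langle a,b\rangle$ for the character that is a quotient of $\nu^b\times\nu^{b-1}\times\dots\times\nu^a$. It has conductor $0$, and $V_r(\langle a,b\rangle)$ is a line for every $r\ge0$.

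\begin{lem}\label{quotient}
A product of blocks with non-increasing exponents is a quotient of a standard module of the same conductor.
\end{lem}
\begin{proof}
Let the \emph{top} of $\langle a,b\rangle$ be $\operatorname{Re}b$, and let the top of an essentially square-integrable block be its exponent. Let $\tau$ be the largest top. We prove the lemma by induction on the rank, with the extra assertion that the exponents of the standard module are at most $\tau$.

If some essentially square-integrable block has exponent $\tau$, then the first block is of this kind. We remove it and apply the inductive hypothesis.

Otherwise, let $\sigma=\langle a,b\rangle$ be the first block with top $\tau$. Let $e$ be its exponent and put $\sigma^-=\langle a,b-1\rangle$. We claim that any block $\sigma'\ne\sigma$ of the product with exponent greater than $e-\frac12$ has irreducible product with both $\sigma$ and $\sigma^-$, and so commutes with them. This is clear unless $\sigma'$ is supported on $\nu^{b+\ZZ}$, and then its exponent is at least $e$. If $\sigma'$ is a character, its segment does not end at $b$, by the choice of $\sigma$. So it lies in $[a,b-1]$, and nested segments give irreducible products \cite{Zel80}. If $\sigma'$ is a twisted Steinberg representation, its exponent lies in $[e,\tau)$, so its segment meets $[a,b-1]$. The product of a character and a twisted Steinberg representation is irreducible when their segments meet \cite{BLM13}. This proves the claim.

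Now move all copies of $\sigma$, say $j$ of them, to the front. The irreducible representation $\sigma^{\times j}$ is a quotient of $(\nu^b)^{\times j}\times(\sigma^-)^{\times j}$. This follows from second adjointness, since $(\nu^b)^{\times j}\otimes(\sigma^-)^{\times j}$ is the only term with its cuspidal support in the opposite Jacquet module, and hence a direct summand. Move the copies of $\sigma^-$ back to their place in the order of exponents, and apply the inductive hypothesis to what follows $(\nu^b)^{\times j}$.
\end{proof}

For the character $\sigma=\alpha^{\deg}$ of $\GL_k(F)$ put
$$P_\sigma(Z)=\prod_{j=1}^{k-1}\big(1+\alpha q^{j-(k-1)/2}Z\big).$$
For other blocks put $P_\sigma=1$. Extend $P_\sigma$ multiplicatively to products of blocks, and let $m(\sigma)=\rk\sigma-\deg P_\sigma$. Then $V(\sigma)$ has Hilbert series $t^c(1-t)^{-m(\sigma)}$, where $c$ is the conductor. A nonzero vector of level $c$ is a \emph{new vector}. The next proposition supplies the Wiener--Hopf factorization.

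\begin{prop}\label{tube}
\begin{enumerate}[(1)]
\item On a product of blocks $\sigma$ we have $\theta(Z)=P_\sigma(Z)\sum_{i=1}^{m(\sigma)}\bar\theta_iZ^i$ for commuting operators $\bar\theta_i$. If the exponents are non-increasing, the monomials in the $\bar\theta_i$, applied to a new vector, form a basis of $V(\sigma)$.
\item Let $\sigma_1,\sigma_2$ be products of unitary blocks, put $m_1=m(\sigma_1)$, and let $\sigma=(\sigma_1\otimes u^{\deg})\times\sigma_2$. Identify $V(\sigma)$ with $V(\sigma_1)\otimes V(\sigma_2)$ by means of the factor $u^{\deg L'}$. Then the operators $u^{-\min(i,m_1)}\bar\theta_i$ are polynomials in $u^{-1}$. For $1\le|u|\le\infty$, the monomials in them, applied to a new vector, form a basis.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For the character $\alpha^{\deg}$ of $\GL_k(F)$, the $q$-binomial theorem gives $\theta(Z)=q^{(1-k)/2}\alpha Z\,P_\sigma(Z)$. The operator $\eta'(Z)$ is given by the same scalar in positive levels, and by $q^{-k}(1+\alpha q^{(k+1)/2}Z)P_\sigma(Z)$ in level zero. By Lemma \ref{coproduct}, $\theta(Z)$ on a product is therefore divisible by the polynomial of the first block.

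Twist the blocks by independent unramified characters. For generic twists the product is irreducible, so any block can be put first, and the polynomials of the blocks are coprime. Hence $P_\sigma$ divides $\theta$ for generic twists, and by continuity for all. The $\bar\theta_i$ and the $\theta_i$ have the same linear span. For non-increasing exponents, Lemmas \ref{standard} and \ref{quotient} show that the monomials span $V(\sigma)$, and the Hilbert series shows that they are a basis.

(2) Let $n_1=\rk\sigma_1$. Lemma \ref{coproduct} gives $\theta(Z)=\theta(uZ)\otimes\eta(Z)+\eta'(uZ)\otimes\theta(Z)$. So as $u\to\infty$, the operator $u^{-\min(i,n_1)}\theta_i$ tends to
$$\theta_i\otimes1\quad(i\le n_1),\qquad\quad\theta_{n_1}\otimes\eta_{i-n_1}+\eta'_{n_1}\otimes\theta_{i-n_1}\quad(i>n_1).$$
Here $\eta'_{n_1}$ is a nonzero scalar. By (1) for $\sigma_1$ and $\sigma_2$, and induction on the level in the second factor, these limits generate $V(\sigma_1)\otimes V(\sigma_2)$ from a new vector.

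Call a polynomial $A(Z)=\sum A_i(u)Z^i$ \emph{$k$-bounded} if $A_i=O(u^{\min(i,k)})$ for all $i$ as $u\to\infty$. Equivalently, $A(Z/u)$ and $u^{-k}A(Z)$ are both bounded. We have $P_\sigma(Z)=P_{\sigma_1}(uZ)P_{\sigma_2}(Z)$, so $P_\sigma(Z/u)$ and $u^{m_1-n_1}P_\sigma(Z)$ have nonzero limits. By Gauss's lemma, $A$ is $m_1$-bounded if and only if $P_\sigma A$ is $n_1$-bounded.

Applied to matrix entries, this shows that the Laurent polynomials $u^{-\min(i,m_1)}\bar\theta_i$ are bounded. Applied to $A=u^{\min(i,m_1)}Z^i$, it shows that the rescaled $\theta_i$ are combinations of the rescaled $\bar\theta_i$ with bounded coefficients. So the limits of the latter also generate, and the Hilbert series gives a basis at $u=\infty$. For finite $|u|\ge1$ we use (1).
\end{proof}

\begin{lem}\label{Speh}
If $\delta$ is square-integrable and ramified, then $V(\Speh(\delta,k))=0$ for $k\ge2$.
\end{lem}
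\begin{proof}
The kernel of $\delta\nu^{1/2}\times\delta\nu^{-1/2}\to\Speh(\delta,2)$ is the generic representation attached to the union and intersection of the two segments \cite{Zel80}. Its conductor is $2c(\delta)$. For an unramified twist of the Steinberg representation of $\GL_l$, $l\ge2$, this is the identity $l+(l-2)=2(l-1)$. In the other cases conductors are additive over the cuspidal support. Comparing Hilbert series proves the case $k=2$. In general $\Speh(\delta,k)$ is a quotient of a product in which one factor is a twist of $\Speh(\delta,2)$.
\end{proof}

Our last local result will determine the intertwining operator on the new vector, to the accuracy that we need.

\begin{lem}\label{Jacquet}
Let $\sigma_1,\sigma_2$ be irreducible and tempered, of ranks $n_1,n_2$ and conductors $c_1,c_2$, and put $c=c_1+c_2$. Take a nonzero $K_1(c)$-fixed vector in $\sigma_1\times(\sigma_2\otimes u^{\deg})$ whose restriction to $\GL_n(\oo)$ is independent of $u$. Let $W(u)$ be its Jacquet integral. Then $W$ is a polynomial with a zero of order exactly $n_1c_2$ at $u=0$ and no other zero in $|u|\le1$.
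\end{lem}
\begin{proof}
Jacquet integrals are Laurent polynomials and define nonzero Whittaker functionals. So Lemma \ref{standard} excludes zeros in $0<|u|\le1$.

For small $u$, we obtain $W(u)$ as follows. Evaluate the vector at $\gamma=\left(\begin{smallmatrix}0&1_{n_1}\\1_{n_2}&x\end{smallmatrix}\right)$, apply Whittaker functionals of $\sigma_1$ and $\sigma_2$, and integrate against $\psi(-x_{n_2,1})\,dx$. Let $x_1,\dots,x_{n_1}$ be the columns of $x$. Put $M_i=\oo^{n_2}+\oo x_1+\dots+\oo x_i$, and let $j_i$ be the length of $M_i/M_{i-1}$. The power of $u$ in the integrand is $\sum j_i$.

The lattice $\gamma\oo^n\cap F^{n_1}=\{w\in\oo^{n_1}:xw\in\oo^{n_2}\}$ has an upper triangular basis matrix $b$ with diagonal entries $\varpi^{j_i}$. The quotient pair of $\gamma(L_c,e_n)$ is $(M_{n_1-1}+\varpi^c\oo x_{n_1},\,x_{n_1})$, of level $\min(j_{n_1},c)$. The integrand vanishes unless this level is $c_2$. In that case the sub-pair is $b(L_{c_1},e_{n_1})$, and it contributes $W_1(b)$, where $W_1$ is the Whittaker function of the new vector of $\sigma_1$. This is zero unless $j_1\ge\dots\ge j_{n_1}$. So all $j_i$ are at least $c_2$, and the order of $W$ is at least $n_1c_2$.

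Suppose now that all $j_i$ equal $c_2$. For a pair $(L,v)$ of level $c_2$ in $F^{n_2}$, let $\varrho_{L,v}\colon L+\oo v\to\oo/\varpi^{c_2}$ have kernel $L$ and send $v$ to $1$. Define an operator on the line $V_{c_2}(\sigma_2)$ by
$$\mathcal Ff(L,v)=\sum_w\psi\big(-\varpi^{-c_2}\varrho_{L,v}(\varpi^{c_2}w)\big)f(L+\oo v,w),$$
where $w$ has level $c_2$ modulo $L+\oo v$. We have $b_{i,i+1}\equiv-\varrho_{M_{i-1},x_i}(\varpi^{c_2}x_{i+1})$, and $W_1(b)$ is a nonzero constant times $\prod_i\psi(\varpi^{-c_2}b_{i,i+1})$. Integrate over $x_{n_1},\dots,x_1$ in turn; the last integration uses the factor $\psi(-x_{n_2,1})$. We find that the coefficient of $u^{n_1c_2}$ is a nonzero multiple of $W_{\mathcal F^{n_1}f}(1)$, where $f$ is the new vector of $\sigma_2$.

It remains to see that $\mathcal F\ne0$. For a lattice $M$, the function $w\mapsto f(M,w)$ on $\varpi^{-c_2}M/M$ has a nonzero Fourier transform on $\Hom(M,\oo/\varpi^{c_2})$. Its value at a non-surjective homomorphism is fixed by a conjugate of $K_1(r)$ with $r<c_2$, and so vanishes. The remaining values are those of $\mathcal Ff$.
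\end{proof}

\section{The geometric count}\label{sec:4}

We return to the global setting. The goal of this section is to identify $Z^{\geom}$.

\begin{prop}\label{geom}
We have $Z^{\geom}=\sum z^{\rk E}y^{-\deg E}t^{\lev v}$, summed over pairs $(E,v)$ with $E\le0$.
\end{prop}

The reduction to nilpotent endomorphisms and to chains of bundles follows \cite{Sch16,MS14}. The independence of the local types of a nilpotent endomorphism is an idea of Mellit \cite{Mel20b}.

\begin{proof}
By Burnside's lemma, the sum equals
$$\sum_{(E,\gamma)}\frac{z^{\rk E}y^{-\deg E}}{|\Aut(E,\gamma)|}\sum_{\gamma v=v}t^{\lev v},$$
where $E\le0$ and $\gamma\in\Aut E$. Decompose $E$ according to the irreducible factors $\pp$ of the characteristic polynomial of $\gamma$. The $\pp$-part is equivalent to a bundle on $X\otimes k(\pp)$ with a nilpotent endomorphism, and fixed vectors lie in the part with $\pp=1$.

So fix $\mu$, and give $(E,\xi)$ the weight that it has in $\Omega_\mu$. For small $y>0$ we regard these weights, divided by $\Omega_\mu$, as probabilities. We must show that the mean of $\sum_{\xi v=0}t^{\lev v}$ is the product over boxes in the definition of $\Omega_X$.

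Put $G_j=\ker\xi^j/\ker\xi^{j-1}$, a bundle of rank $n_j$. Then $\xi$ gives injections $\cdots\subset G_2\subset G_1$, and $E\le0$ if and only if $G_1\le0$. Fix this chain. Let $\bar E=E/G_1$, with its induced endomorphism $\bar\xi$. Then $(E,\xi)$ is an extension of $(\bar E,\bar\xi)$ by $(G_1,0)$ whose connecting map is the given injection $G_2\to G_1$.

Extensions and their automorphisms are given by $\mathbb H^1$ and $\mathbb H^0$ of the complex of sheaves $\mathcal Hom(\bar E,G_1)\to\mathcal Hom(\bar E,G_1)$, whose differential is composition with $\bar\xi$. Let $\mathcal H^0,\mathcal H^1$ be its cohomology sheaves. There is an exact sequence
$$0\to H^1(\mathcal H^0)\to\mathbb H^1\to H^0(\mathcal H^1)\to0,$$
and $\mathcal H^1$ modulo torsion is $\mathcal Hom(G_2,G_1)$. Since $\chi(\mathcal H^0)=\chi(\mathcal H^1)$, the extensions with the given connecting map have total mass $q^{-\chi(G_2,G_1)}$. Their classes in the completed stalks of $\mathcal H^1$ are independent, and uniform among the lifts of that map.

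By induction, the chain has weight $\prod_jy^{-\deg G_j}q^{-\chi(G_{j+1},G_j)}$, divided by its number of automorphisms. Given the chain, the completions $(E_x,\xi)$ are independent. Each is distributed as a strictly upper triangular block matrix whose superdiagonal blocks are the given injections and whose higher blocks are Haar-random.

Next fix only $G_1$ and the generic fibres of the $G_j$. The chain is then given by independent choices of lattices at the places. By Riemann--Roch, its weight is proportional to $\prod_{j\ge2}(yq^{n_{j+1}-n_{j-1}})^{-\deg G_j}$. From now on we work at one place $x$, and write $q,y,t$ for $q^{\deg x},y^{\deg x},t_x$.

Choose a basis of $G_{1,x}$ adapted to the generic flag. Successively, $G_{j,x}$ has a basis that is upper triangular in terms of the first $n_j$ basis vectors of $G_{j-1,x}$, with diagonal entries $\varpi^{e_{ij}}$. There are $q^{\sum_i(n_j-i)e_{ij}}$ lattices with this diagonal, and Haar-random entries above the diagonal produce each of them equally often. Increasing $e_{ij}$ by one increases the colength of $G_k$ by one for $j\le k\le\mu_i$. So the $e_{ij}$, for $2\le j\le\mu_i$, are independent geometric variables with ratios
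$$\rho_{ij}=q^{n_j-i}\prod_{k=j}^{\mu_i}yq^{n_{k+1}-n_{k-1}}=y^{\mu_i-j+1}q^{i^*-1-n_{j-1}},\qquad i^*=n_{\mu_i}+n_{\mu_i+1}+1-i.$$
The map $i\mapsto i^*$ reverses the order of the rows of $\mu$ of each given length.

Index the resulting basis of $E_x$ by the boxes $(i,j)$, ordered first by $j$ and then by $i$. The columns $(i,1)$ of $\xi$ are zero. For $j\ge2$, column $(i,j)$ has a pivot $\varpi^{e_{ij}}$ in row $(i,j-1)$, zeros below it, and Haar-random entries above it.

We solve $\xi v=0$ in $(F_x/\oo_x)^{|\mu|}$ from the last row upwards, and choose the $n_1$ free coordinates at the end. Let $A(t)$ be the generating series, by level, of the expected number of partial solutions. If a partial solution has level $k$, a Haar-random combination of its coordinates is uniform in $\varpi^{-k}\oo_x/\oo_x$. The three kinds of step therefore act as follows.
\begin{itemize}
\item A row without a pivot replaces $A(t)$ by $A(t/q)$.
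\item A row whose pivot has ratio $\rho$ introduces a new coordinate, and multiplies $A(t)$ by $1+(1-q^{-1})\sum_{s\ge1}(q\rho t)^s=(1-\rho t)/(1-q\rho t)$.
\item A free coordinate replaces $A(t)$ by $A(qt)(1-t)/(1-qt)$.
\end{itemize}
After the pivot of column $(i,j)$ there remain $n_1-n_{j-1}$ rows without a pivot and $n_1$ free coordinates. So the variable $t$ in its factor is eventually multiplied by $q^{n_{j-1}}$. The local mean is thus
$$\prod_{i=1}^{n_1}\frac{1-q^{i-1}t}{1-q^it}\prod_{\substack{(i,j)\in\mu\\ j\ge2}}\frac{1-q^{i^*-1}y^{\mu_i-j+1}t}{1-q^{i^*}y^{\mu_i-j+1}t}=\prod_{(i,j)\in\mu}\frac{1-q^{i-1}y^{j-1}t}{1-q^iy^{j-1}t}.$$
Taking the product over all places completes the proof.
\end{proof}

\section{The spectral count}\label{sec:5}

Choose a unitary $\pi$ in each twist class of cuspidal representations. By Lemma \ref{Speh}, $\Pi=\Speh(\pi,k)$ has vectors fixed by some $K_1(D)$ only if $k=1$ or $\pi$ is everywhere unramified. Call such $\Pi$ \emph{relevant}. By Lemma \ref{coproduct}, only Eisenstein series induced from relevant representations give functions on pairs. The local components of a relevant $\Pi$ are products of unitary blocks.

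We attach to $\Pi$ the integers $k$, $m=\rk\pi$ and $r=r(\pi)=r(\Pi)$, the conductor $c$ of $\pi$, and a new vector $\varphi_\Pi$ of level $c$. Multiplication by $\omega^{\deg}$, for $\omega^r=1$, preserves the line of $\varphi_\Pi$. So $\varphi_\Pi$ is supported in degrees lying in one class $d_\Pi$ modulo $r$.

The intertwining operator from $\Pi_\lambda\times\Pi'_{\lambda'}$ to $\Pi'_{\lambda'}\times\Pi_\lambda$ takes $\lambda^{\deg}\varphi_\Pi\otimes\lambda'^{\deg}\varphi_{\Pi'}$ to a multiple of $\lambda'^{\deg}\varphi_{\Pi'}\otimes\lambda^{\deg}\varphi_\Pi$. Call the scalar $S_{\Pi,\Pi'}(u)$, where $u=\lambda'/\lambda$. It is a rational function without zeros or poles on $|u|=1$. It is invariant under $r$-th and $r'$-th roots of unity, and $S_{\Pi,\Pi'}(u)S_{\Pi',\Pi}(1/u)=1$.

\begin{prop}\label{winding}
We have $S_{\Pi,\Pi}(1)=-1$. The winding number of $S_{\Pi,\Pi'}$ on the unit circle is
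$$B(\Pi,\Pi')=(2g-2)mm'\min(k,k')+m\deg c'+m'\deg c+r\,\delta_{\Pi,\Pi'}.$$
\end{prop}
\begin{proof}
Suppose first that $k=k'=1$. We compare Whittaker coefficients in the functional equation of the Eisenstein series. Evaluate them at a diagonal element that makes the additive character unramified; its entries have degrees $(2g-2)j$ for $j=m+m'-1,\dots,0$. After unfolding, the inducing character at this element contributes
$$\lambda^{(g-1)m(m-1)}\lambda'^{(g-1)m'(m'-1)}\cdot\lambda'^{(2g-2)mm'}.$$
The first two factors also occur on the other side of the functional equation. So does the monomial $\lambda^{\deg c}\lambda'^{\deg c'}$ by which our vectors differ from those of Lemma \ref{Jacquet}. Hence
$$S_{\pi,\pi'}(u)=C\,u^{(2g-2)mm'}\,\frac{\mathbf W_{\pi,\pi'}(u)}{\mathbf W_{\pi',\pi}(1/u)},\qquad\mathbf W_{\pi,\pi'}(u)=\prod_xW_x(u^{\deg x}),$$
where $C$ is a constant, equal to $1$ if $\pi=\pi'$.

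By the Casselman--Shalika formula, almost all factors are those of $L(u/q,\pi\times\pi'^\vee)^{-1}$. Together with Lemma \ref{Jacquet}, this shows that $\mathbf W_{\pi,\pi'}$ is holomorphic on $|u|\le1$ and vanishes to order $m\deg c'$ at $0$. Its only other zeros there are simple zeros at $u^r=1$ when $\pi=\pi'$. Both claims follow in this case.

In the remaining cases we may assume by symmetry that $\pi$ is everywhere unramified. Write $L(u)=L(u,\pi\times\pi'^\vee)$. Then $S_{\pi,\pi'}(u)$ is $L(u)/L(u/q)$ times a monomial and finitely many scalars. Each scalar is the action of a normalized intertwining operator on the new vector of $\chi\times\delta$, for an unramified character $\chi$ and a square-integrable $\delta$.

Such a scalar is rational, has constant modulus on $|u|=1$, and is holomorphic on $0<|u|<1$ \cite{MW89,HL13}. It has no zero there. Indeed, the operator is injective unless $\delta$ is an unramified twist of the Steinberg representation of some $\GL_l$. Then any kernel is a twisted Steinberg representation of $\GL_{l+1}$, of conductor $l$, whereas the new vector has level $l-1$. By reflection, each scalar is a monomial. Comparing winding numbers with the case already proved, we get $S_{\pi,\pi'}(u)=C\,L(u)/L(u/q)$.

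Now $\Pi$ is a quotient of $\pi\nu^{(k-1)/2}\times\dots\times\pi\nu^{(1-k)/2}$, compatibly with new vectors, and similarly for $\Pi'$. Intertwining operators are multiplicative, and the resulting product telescopes, as in the unramified case \cite{Yu23}:
$$S_{\Pi,\Pi'}(u)=C\prod_l\frac{L(uq^{(l-1)/2})}{L(uq^{-(l+1)/2})},\qquad l=|k-k'|+1,\ |k-k'|+3,\ \dots,\ k+k'-1.$$
There are $\min(k,k')$ factors. Each has winding number $\deg L=(2g-2)mm'+m\deg c'$, with an extra $r$ if $l=1$ and $\pi=\pi'$. Since $c'\ne0$ forces $k'=1$, the total is $B(\Pi,\Pi')$.

If $\Pi=\Pi'$, everything is unramified, so $C>0$ and $L$ has root number $1$. At $u=1$ the factor with $l=1$ is then negative and the others are positive. Since $S_{\Pi,\Pi}(1)^2=1$, the value is $-1$.
\end{proof}

Splitting the Laurent series of $\log(-u^{-B}S_{\Pi,\Pi'})$, we can write
\begin{equation}\label{WH}
S_{\Pi,\Pi'}(u)=-u^{B(\Pi,\Pi')}\,\beta_{\Pi',\Pi}(1/u)/\beta_{\Pi,\Pi'}(u),
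\end{equation}
where the functions $\beta$ are holomorphic and nonzero on $|u|\le1$. For $\Pi=\Pi'$ this uses $S_{\Pi,\Pi}(1)=-1$, which allows us to take the logarithm odd under $u\mapsto1/u$. The functions $\beta$ and $u^B$ inherit the invariance of $S$ under roots of unity.

\begin{defn}
A \emph{spectral particle} is a couple $(\Pi,d)$ with $\Pi$ relevant and $d\equiv d_\Pi\pmod r$. Its rank is $km$ and its degree is $d$. For a finite set $I$ of spectral particles, let $m(I)$ and $c(I)$ be the sums of the corresponding invariants. A \emph{state} $(A,e)$ is a finite set $A$ of distinct spectral particles, together with integers $e_{x,i}\ge0$, almost all zero, indexed by places $x$ and $1\le i\le m(A)$. Its level is $c(A)+\sum e_{x,i}\,x$. For $I\subset A$ put
$$\deg(I,e)=\sum_{(\Pi,d)\in I}d+\sum_{\{(\Pi,d),(\Pi',d')\}\subset I}B(\Pi,\Pi')+\sum_{x,i}e_{x,i}\deg x\cdot\max(m(I)-i,0),$$
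where the middle sum is over subsets with two elements.
\end{defn}

The main result of this section is that pairs and states are equinumerous in suitable regions.

\begin{prop}\label{count}
Fix $n$ and $D$, and let $R$ be sufficiently large. Let $h\colon\{0,\dots,n\}\to\ZZ$ satisfy $h(0)=0$ and $2h(j)-h(j-1)-h(j+1)\ge R$ for $0<j<n$. In rank $n$ and level $D$, the following sets have the same cardinality:
\begin{itemize}
\item the pairs with $\deg E=h(n)$ and $\deg E'\le h(\rk E')$ for all subbundles $E'$;
\item the states with $\deg(A,e)=h(n)$ and $\deg(I,e)\le h(\rk I)$ for all $I\subset A$.
\end{itemize}
\end{prop}

We begin by attaching a wave packet to each state. Order $A$ as $(\Pi_j,d_j)_{1\le j\le\ell}$, and let $\varphi_\lambda=\bigotimes_j\lambda_j^{\deg}\varphi_{\Pi_j}$ be the new vector of $\Pi_{1,\lambda_1}\times\dots\times\Pi_{\ell,\lambda_\ell}$. Let $\bar\theta_{x,i}$ be the operators of Proposition \ref{tube} at $x$, and put
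$$\Theta_{x,i}=\Big(\prod_j\lambda_j^{m_j}\Big)^{-\deg x}\bar\theta_{x,i},\qquad
\varphi_{\lambda,e}=\prod_{j<l}\lambda_l^{-B(\Pi_j,\Pi_l)}\beta_{\Pi_j,\Pi_l}(\lambda_l/\lambda_j)\cdot\prod_{x,i}\Theta_{x,i}^{e_{x,i}}\,\varphi_\lambda.$$
With $\mathcal E$ denoting the Eisenstein series, define
$$\Psi(A,e)=\int_{|\lambda_j|=1}\prod_j\lambda_j^{-d_j}\,\mathcal E(\varphi_{\lambda,e})\,d\lambda.$$
The operator $\Theta_{x,i}$ is homogeneous of degree $(i-m(A))\deg x$ in $\lambda$. Hence $\Psi(A,e)$ is supported in degree $\deg(A,e)$.

By Proposition \ref{tube}(1), the $\varphi_{\lambda,e}$ of level $D$ form a continuous frame, over the torus, of the vectors of level $D$. Intertwining operators commute with the $\Theta_{x,i}$. So by \eqref{WH}, exchanging two adjacent factors changes the frame by a sign. Replacing $\lambda_j$ by $\omega\lambda_j$, with $\omega^{r_j}=1$, multiplies it by $\omega^{d_{\Pi_j}}$. In this frame, the equivariant sections are thus alternating functions whose Fourier coefficients are indexed by states. By the spectral decomposition, $\Psi$ extends in rank $n$ and level $D$ to a bounded isomorphism
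$$\Psi\colon\ell^2(\text{states})\to L^2(\text{pairs}).$$

Fix $0<n'<n$. A \emph{split state} is a triple $(A,e,I)$ with $I\subset A$ of rank $n'$. Define $\Psi'(A,e,I)$ by the same integral, with $I$ ordered first and with the Eisenstein series of the Levi subgroup $\GL_{n'}\times\GL_{n-n'}$. Then $\Psi'=(\Psi\otimes\Psi)U$. Here $U$ is multiplication, on each torus, by the continuous invertible matrix that expresses the frame $\varphi_{\lambda,e}$ in the product of the frames for $I$ and $A\smallsetminus I$. So $\Psi'$ is a bounded isomorphism from $\ell^2(\text{split states})$ to $L^2(\text{split pairs})$. Let $\iota$ be the bounded map $(A,e)\mapsto\sum_I\pm(A,e,I)$, where the sign is that of the reordering.

The \emph{slope vector} of a pair is $(\kappa_1,\dots,\kappa_n)$. That of a state lists the slopes of its particles in non-increasing order, each repeated according to its rank. For split objects we list the first part and then the second. This defines $\gap_{n'}$ for states and split states, and it lets functions on $\RR^n$ act on all four spaces by multiplication. Part (2) of the next lemma is a form of the asymptotics familiar from scattering theory; compare \cite{SV17}.

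\begin{lem}\label{packets}
\begin{enumerate}[(1)]
\item For every integer $j$, the map $\Psi'$ takes the sequences supported on $\deg(I,e)>j$ onto the functions supported on $\deg E'>j$.
\item The norm of $\one_{\gap_{n'}>\tau}\,(\Psi-\Psi'\iota)$ tends to $0$ as $\tau\to\infty$.
\item Let $f\colon\RR^n\to[0,1]$ be symmetric and $\delta$-Lipschitz. Then $\|f\Psi-\Psi f\|\to0$ as $\delta\to0$, uniformly in $f$. The same holds for $\Psi'$ and functions symmetric in each of the two groups of variables.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $|u|=1$, substitute $u\lambda_j$ for $\lambda_j$, $j\in I$, in the integral. This gives
$$u^{-\deg E'}\,\Psi'\,u^{\deg(I,e)}=(\Psi\otimes\Psi)U_u.$$
The matrix $U_u$ is obtained from $U$ by two changes. For $j\in I$ and $l\notin I$, the factor $\beta(\lambda_l/\lambda_j)$ becomes $\beta(\lambda_l/u\lambda_j)$. The operator $\bar\theta_{x,i}$ becomes the rescaled operator of Proposition \ref{tube}(2), with parameter $u^{\deg x}$. Here we have used $\max(m(I)-i,0)-m(I)=-\min(i,m(I))$.

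By that proposition and the properties of $\beta$, both $U_u$ and its inverse extend holomorphically to $1\le|u|\le\infty$, uniformly on the torus. Hence $\Psi'$ and $\Psi'^{-1}$ have no homogeneous component that lowers the degree of the first part.

(2) We use the formula for the constant term of an Eisenstein series (\cite[II.1.7]{MW95}; see \cite{BL24} for non-cuspidal data). The terms in which every $\Pi_j$ goes entirely into one factor of the Levi subgroup give $\Psi'\iota$. Each other term involves a proper constant term of some $\Speh(\pi,k)$, and such a constant term lies in $\Speh(\pi,k_1)\nu^{-k_2/2}\otimes\Speh(\pi,k_2)\nu^{k_1/2}$ with $k_1,k_2\ge1$.

Let $\mathcal T$ be translation of the first factor by a central id\`ele of degree one. It is unitary and shifts $\gap_{n'}$ by $1$. The other terms are eigenfunctions of $\mathcal T$, with eigenvalues continuous in $\lambda$ and of modulus at most $q^{-1/2}$. Their sum $\mathcal R(\lambda)$ is regular on the torus, being a difference of regular functions. So it is killed by a monic polynomial in $\mathcal T$, of some degree $J$, with these eigenvalues as roots. It follows that
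$$\mathcal T^s\mathcal R(\lambda)=\sum_{j<J}b_{s,j}(\lambda)\,\mathcal T^j\mathcal R(\lambda),\qquad b_{s,j}(\lambda)=O(q^{-s/4}).$$
Let $C$ be as in Lemma \ref{cusp}. On the strip $C<\gap_{n'}\le C+J$, the norm of $\int a(\lambda)\mathcal R(\lambda)\,d\lambda$ is $O(\|a\|_2)$ for every $a$, because wave packets are bounded on the group and on the Levi subgroup. Applying this to $ab_{s,j}$, we bound the norm on the strip $C+s<\gap_{n'}\le C+s+1$ by $O(q^{-s/4}\|a\|_2)$. Now sum over $s$.

(3) We use induction on $n$. The claim in lower ranks gives the claim for $\Psi\otimes\Psi$, one factor at a time. The operator $U$ is a convolution in the variables $d_j$, and is a norm limit of convolutions of finite range. So it almost commutes with $f$, which proves the claim for $\Psi'$.

Fix a large $\tau$. Since $f\iota=\iota f$, part (2) shows that $f\Psi-\Psi f$ is small on each region $\gap_{n'}>\tau$. Let $Y$ be the set of remaining pairs. It is finite in each degree, so in each degree $\one_Y\Psi$ is close in norm to an operator involving only finitely many states. A central id\`ele of degree one shifts all slopes of pairs and states by $1$, compatibly with $\Psi$ up to unitary scalars. So these states can be taken at bounded distance from the pairs of $Y$ of the same degree, uniformly in the degree. On such sets $f$ is constant up to $O(\delta)$, which proves the claim.
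\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
We work in degree $h(n)$. Let $\Lambda$ and $\Lambda^*$ be the projections onto the two finite sets in the statement. Let $\chi_{n'}$ be the continuous piecewise linear function of $\gap_{n'}$ that is $0$ up to $R/4$ and $1$ from $R/2$ on.

For a pair outside the first set, choose $n'$ maximizing $\kappa_1+\dots+\kappa_{n'}-h(n')$. The maximum is positive, so $0<n'<n$. We have $\kappa_{n'}\ge h(n')-h(n'-1)$ and $\kappa_{n'+1}\le h(n'+1)-h(n')$. Therefore
\begin{equation}\label{badpair}
\chi_{n'}=1\quad\text{and}\quad\deg E'>h(n'),
\end{equation}
where $E'$ is the Harder--Narasimhan subbundle of rank $n'$.

For a state outside the second set, choose $I$ maximizing $\deg(I,e)-h(\rk I)$, and let $n'=\rk I$. Since $n$ and $D$ are fixed, $\deg(I,e)=\sum_Id+O(1)$. Removing or adding one particle and using the concavity of $h$, we see that the slopes in $I$ exceed the others by at least $R-O(1)$. So for large $R$,
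\begin{equation}\label{badstate}
\chi_{n'}=1\quad\text{and}\quad\deg(I,e)>h(n'),
\end{equation}
where $I$ consists of the particles giving the $n'$ largest slopes.

Fix $n'$ and write $\chi=\chi_{n'}$. On the support of $\chi$, pairs are identified with split pairs by Lemma \ref{cusp}, and states are identified with split states by this choice of $I$. Let $\approx$ denote equality up to $o(1)\|a\|$ as $R\to\infty$, uniformly in $h$. By parts (2) and (3) of Lemma \ref{packets}, for every $a\in\ell^2(\text{states})$,
$$\Psi\chi a\approx\chi\Psi a\qquad\text{and}\qquad\chi\Psi a\approx\chi\Psi'\iota a\approx\Psi'\chi\iota a.$$

Suppose that $a$ is supported on \eqref{badstate}. Then $\chi a=a$, and $\Psi'\chi\iota a$ is supported on $\deg E'>h(n')$ by Lemma \ref{packets}(1). Hence $\Lambda\Psi a\approx0$.

Suppose instead that $\Psi a$ is supported on \eqref{badpair}. Then $a\approx\chi a$ and $\chi\iota a\approx\Psi'^{-1}\Psi a$. The latter is supported on $\deg(I,e)>h(n')$ by Lemma \ref{packets}(1). Hence $\Lambda^*a\approx0$.

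Summing over $n'$, we find that $\Lambda\Psi(1-\Lambda^*)$ and $\Lambda^*\Psi^{-1}(1-\Lambda)$ have norm $o(1)$. So the two composites of $\Lambda\Psi\Lambda^*$ and $\Lambda^*\Psi^{-1}\Lambda$ are close to $\Lambda$ and to $\Lambda^*$. For large $R$ the two projections therefore have the same rank.
\end{proof}

\section{Proof of the counting formula}\label{sec:6}

We now combine Propositions \ref{geom} and \ref{count}. They use different truncations, and Lemma \ref{boundary} will show that this does not affect residues.

\begin{proof}[Proof of Theorem \ref{Thm1}]
Fix $N$, and work modulo $z^{N+1}$ and modulo all $t^D$ with $\deg D>N$. Only finitely many relevant $\Pi$ then play a role. Let $h(j)=-Rj^2$ with $R$ a large integer, and put
$$Z_h=\sum z^{\rk E}y^{-\deg E}t^{\lev v},$$
summed over pairs with $\deg E'\le h(\rk E')$ for every subbundle $E'$, including $E$ itself.

We first apply Lemma \ref{boundary} with indecomposable bundles as particles. Their Harder--Narasimhan slopes have gaps at most $\max(2g-2,0)$, so there are finitely many of each rank and degree. By Krull--Schmidt, configurations are bundles $E$. Give $E$ the weight $\sum t^{\lev v}$, summed over the $\Aut E$-orbits of $v$. By Lemma \ref{cusp}, this weight is multiplicative across large gaps in the slopes.

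Multiply it by the indicator of $E\le0$, or by the indicator of the condition in $Z_h$. Each condition bounds the slopes from above, and is unaffected by adding summands of very negative slope. So both weights are local, and they agree when all slopes are very negative. By Proposition \ref{geom}, the coefficients of $\log(Z_h/Z^{\geom})$ are Laurent polynomials in $y$. It therefore suffices to show that $Z_h$ and $Z^{\spec}$ have the same residue.

Lowering $h(n)$ preserves the hypothesis of Proposition \ref{count} in rank $n$. Hence
$$Z_h=\sum z^{\rk A}y^{-\deg(A,e)}t^{\lev(A,e)},$$
summed over states with $\deg(I,e)\le h(\rk I)$ for all $I\subset A$. Call such states \emph{allowed}. Take new variables $s_x$, truncated in the same way as the $t_x$. For a set $A$ of spectral particles put
$$w(A)=\prod_{i=1}^{m(A)}\zeta(y^is)^{-1}\sum_{e:\ (A,e)\text{ allowed}}\ \prod_{x,i}(y^{i\deg x}s_x)^{e_{x,i}},$$
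and put $w=0$ on multisets with a repeated particle.

Indices $i\ge m(A)$ do not affect the conditions on $e$. So $w(A)$ is unchanged if $i$ runs up to $N$ in both the product and the sum. Adding particles of very negative slope does not affect the conditions either, and without the conditions $w(A)$ would be $1$. Thus $w$ is local. For very negative slopes it agrees with the indicator of sets of distinct particles of degree at most $0$.

Take a variable $\xx_\Pi$ for each $\Pi$. By Lemma \ref{boundary}, the series
$$G=\sum_Aw(A)\prod_{(\Pi,d)\in A}\xx_\Pi y^{-d}\qquad\text{and}\qquad G_0=\prod_{(\Pi,d),\ d\le0}(1+\xx_\Pi y^{-d})$$
have coefficients rational in $y$, and have the same residue.

For a monomial $s^{D'}\prod\xx_\Pi^{\gamma_\Pi}$, consider the multiset in which $\Pi$ occurs $\gamma_\Pi$ times. Let $B(\gamma)$ be the sum of $B$ over its unordered pairs of members, and let $c$ be its total conductor. Put $n_j=\sum_{k(\Pi)\ge j}\gamma_\Pi m(\Pi)$. By the definition of $\deg(A,e)$, the series $Z_h$ is the value of $G^\Phi$ at $\xx_\Pi=z^{\rk\Pi}t^{c(\Pi)}$ and $s=t$, where
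$$\Phi=y^{-B(\gamma)-n_1\deg D'}\prod_{i=0}^{n_1-1}\zeta(y^{-i}t).$$
This is a multiplier, because $B(\gamma)$ is quadratic and $\sum_{i<n_1}i^k$ is a polynomial of degree $k+1$ in $n_1$. By Lemma \ref{twist}, we may replace $G$ by $G_0$, which does not involve $s$.

By Euler's identity, the coefficient of $\xx_\Pi^j$ in $G_0$ is $y^{rj(j-1)/2}\prod_{i=1}^j(1-y^{ri})^{-1}$, up to a power of $y$ linear in $j$. The term $r\,\delta_{\Pi,\Pi'}$ of $B$ cancels the factor $y^{rj(j-1)/2}$. What remains is
$$\prod_\Pi\prod_{i\ge0}(1-\xx_\Pi y^{r(\Pi)i})^{-1},$$
whose residue is $\sum_\Pi\Li_2(\xx_\Pi)/r(\Pi)$. By Lemma \ref{twist} again, we may replace this series by
$$\exp\Big(\frac1{1-y}\sum_\Pi\frac{\Li_2(\xx_\Pi)}{r(\Pi)}\Big).$$
The sum of $mm'\min(k,k')$ over all ordered pairs of members, including the diagonal, is $\sum n_j^2$. So up to a linear power of $y$, the rest of the multiplier is
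$$y^{(1-g)\sum n_j^2-n_1\deg c}\prod_{i=0}^{n_1-1}\zeta(y^{-i}t).$$
Now specialize the $\xx_\Pi$ and collect the terms with given $n_1\ge n_2\ge\cdots$. The representations with $k=1$ contribute $P_{n_1-n_2}(y^{-n_1}t)$. Those with a given $k\ge2$ are everywhere unramified and contribute $P_{n_k-n_{k+1}}(0)$. The total rank is $\sum n_j$. The result is $Z^{\spec}$, which proves the first assertion.

Finally,
$$[z^n]\log\big(Z^{\spec}/Z^{\spec}_{<n}\big)=\frac{y^{(1-g)n^2}\,a_n(y^{-n}t)}{1-y}\prod_{i=0}^{n-1}\zeta(y^{-i}t).$$
Multiplying by $1-y$ and letting $y\to1$ gives $\zeta(t)^na_n(t)$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
(1) To compute $a_n(D)$, we may set $t_x=0$ outside the support of $D$. The recursion then involves only the degrees of the remaining places and the functions $\Omega_\mu$ of the constant field extensions of $X$. By Theorem \ref{Schiffmann}, the Laurent coefficients of these functions at $y=1$ are universal Laurent polynomials in the $\alpha_k$ over $\QQ(q)$, with denominators that do not vanish for $q>1$. The limit in Theorem \ref{Thm1} extracts the coefficient of $(1-y)^{-1}$, so the claim follows by induction on $n$.

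(2) Put $t_x=T^{\deg x}$, so that $\zeta$ becomes the zeta function of $X$. Assume the claim in ranks less than $n$. Then $[z^n]\log(Z^{\geom}/Z^{\spec}_{<n})$ has the form $A(y,T)/C(y,T)$, where $A\in\QQ(y)[T]$, $C\in\QQ[y^{\pm1},T]$ and $C(y,0)=1$. By Theorem \ref{Thm1}, its coefficients as a power series in $T$ have at most simple poles at $y=1$. The same is therefore true of the coefficients of $A$. Hence
$$\sum_Da_n(D)T^{\deg D}=\zeta(T)^{-n}\,C(1,T)^{-1}\lim_{y\to1}(1-y)A(y,T)$$
is a rational function.
\end{proof}

\end{document}
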